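\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\Rel}{\operatorname{Rel}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}

\title[Effective hyperbolicity in large genus]
{The Kontsevich--Zorich cocycle in large genus: an effective lower bound for every exponent}
\author{Claude}
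\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_g$ of the Kontsevich--Zorich cocycle over the principal stratum of Abelian differentials of genus $g$. We prove that the $m$-th smallest of them is at least $c\,(m/g)^{14}$, where $c>0$ is an absolute constant. This is an effective form of Forni's theorem $\lambda_g>0$, uniform in the genus. The same bound holds in any stratum whose multiple zeros have total order at most a fixed fraction of $m$. As a consequence, the spectral distribution puts no mass at zero in the large genus limit, and the geometric mean of the exponents stays bounded below. We also give applications to Teichm\"uller curves and to deviations of trajectories.
\end{abstract}
\maketitle

\section{Introduction}

Fix a genus $g\ge2$ and a partition $\beta=(\beta_i)$ of $2g-2$. We write $\cH(\beta)$ for the space of translation surfaces $X=(M,\omega)$ whose labelled zeros have orders $\beta_i$. It will be convenient to normalize all surfaces to have \emph{area $g$}. We always assume that some $\beta_i$ equals $1$, so that $\cH(\beta)$ is connected \cite{KZ}. The \emph{principal stratum} $\cH(1,\dots,1)$ is the one that contains the generic Abelian differential.

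The group $G=SL(2,\R)$ acts ergodically on $\cH(\beta)$ with respect to the Masur--Veech probability measure $\nu$. The Teichm\"uller flow is the action of
\[
a^t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix}.
\]
Parallel transport of $H^1(M,\R)$ along this flow is the Kontsevich--Zorich cocycle. Its Lyapunov exponents, measured in the Hodge norm, are $\pm\lambda_1,\dots,\pm\lambda_g$, where
\[
1=\lambda_1\ge\lambda_2\ge\dots\ge\lambda_g\ge0 .
\]

\begin{definition}[multiple part]
The \emph{multiple part} of $\beta$ is $\ell(\beta)=\sum_{\beta_i\ge2}\beta_i$. It vanishes exactly for the principal stratum.
\end{definition}

Our main result is the following.

\begin{theorem}\label{t:main}
There are absolute constants $c>0$ and $C_0$ with the following property. For every $g\ge2$, every $\beta$ as above, and every integer $m$ with $1\le m\le g$ and $m\ge C_0\,\ell(\beta)$,
\[
\lambda_{g+1-m}\ \ge\ c\,\Big(\frac mg\Big)^{14}.
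\]
In the principal stratum this holds for all $1\le m\le g$. In particular $\lambda_g\ge c\,g^{-14}$ there.
\end{theorem}

Forni \cite{Forni} proved that $\lambda_g>0$ in every stratum, and Avila and Viana \cite{AV} proved that the exponents are distinct. Filip \cite{Filip} described the zero exponents of arbitrary $G$-invariant measures. These results are qualitative. Bonatti, Eskin and Wilkinson \cite{BEW} showed that the exponents vary continuously with the invariant measure inside one stratum, but this does not compare different genera.

The known quantitative results concern sums of exponents. The full sum is computed in \cite{Kontsevich,EKZ}. The inequalities of Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ} bound the sums $\lambda_1+\dots+\lambda_k$ from below, and so they bound the sums of the smallest exponents from \emph{above}. We know of no earlier lower bound for $\lambda_g$ in these strata with an explicit dependence on $g$.

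\head{Remark.}
Theorem~\ref{t:main} falls short of a full description of the spectrum in large genus. We do not prove that the spectrum has a limiting distribution, and we prove nothing about strata such as $\cH(2g-2)$. The power $14$ comes from the method. We expect the true order of $\lambda_{g+1-m}$ in the principal stratum to be $m/g$.
\medskip

Here is the idea of the proof. By a formula of Forni, the sum of the $m$ smallest exponents measures how fast a certain $m\times m$ block of the period matrix moves under $a^t$. This block is determined by the backward Oseledets flag. The invariance of that flag under the unstable horocycle flow is a starting point of \cite{BEW}. We use instead its invariance under the real Rel deformations, which slide the zeros horizontally and which $a^t$ also expands. If the block barely moves under $a^t$, then it barely moves under real Rel. But sliding a simple zero changes the period matrix by the square of the evaluation at that zero, and a large space of holomorphic forms cannot be small at almost all the zeros.

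The passage from $a^t$ to Rel is a quantitative form of the Mautner phenomenon, which Chaika and Weiss \cite{CW} applied to Rel. The idea that vanishing exponents force rigidity in directions transverse to the $G$-orbits appears, in qualitative form, in the work of Avila, Eskin and M\"oller \cite{AEM}. The way we remove poles in Section~\ref{s:sampling} follows Forni's estimate for the gap $1-\lambda_2$ in \cite{Forni}. The proof of Theorem~\ref{t:main} uses neither the positivity nor the simplicity of the exponents.

Throughout, $c$, $C$ and their indexed variants are positive absolute constants. The unindexed ones may change from line to line.

\section{Applications}

\subsection{The spectrum in large genus}

In the principal stratum, the formula of Eskin, Kontsevich and Zorich \cite{EKZ} and the asymptotics of Siegel--Veech constants \cite{Aggarwal,CMSZ} give
\[
\lambda_1+\dots+\lambda_g=\frac g4+O(1).
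\]
Together with $\lambda_i\le1$, this still allows three quarters of the exponents to tend to $0$ as $g\to\infty$. Theorem~\ref{t:main} shows that no positive proportion of them can do so.

\begin{corollary}\label{c:count}
For every $\epsilon>0$,
\[
\#\{i\le g:\lambda_i\le\epsilon\}\ \le\ C\epsilon^{1/14}g+C_0\,\ell(\beta).
\]
Hence, along any sequence of strata with $\ell(\beta)/g\to0$, every weak limit of the measures $\frac1g\sum_i\delta_{\lambda_i}$ gives mass at most $C\epsilon^{1/14}$ to $[0,\epsilon)$. In the principal stratum,
\[
(\lambda_1\lambda_2\cdots\lambda_g)^{1/g}\ge c .
\]
\end{corollary}

\begin{proof}
Suppose that exactly $m\ge1$ of the $\lambda_i$ are at most $\epsilon$. Then either $m<C_0\ell(\beta)$, or $c(m/g)^{14}\le\epsilon$. This gives the first two assertions. For the last one, multiply the bounds of Theorem~\ref{t:main} and use $g!\ge(g/e)^g$.
\end{proof}

\subsection{Teichm\"uller curves and other affine manifolds}

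Each affine invariant submanifold $\cN$ of a stratum carries an ergodic $G$-invariant probability measure $\nu_\cN$, with exponents $\lambda_i(\cN)$. We recall two facts.

\begin{itemize}
\item There are countably many affine invariant submanifolds. Any sequence $\cN_k$ of them has a subsequence along which $\nu_{\cN_k}\to\nu_\cN$, for an affine invariant submanifold $\cN$ that contains all members of the subsequence \cite{EMM}.
\item If $\nu_{\cN_k}\to\nu_\cN$, then $\lambda_i(\cN_k)\to\lambda_i(\cN)$ for every $i$ \cite{BEW}.
\end{itemize}

\begin{corollary}
In the principal stratum of genus $g$ there are finitely many proper affine invariant submanifolds such that every affine invariant submanifold $\cN$ contained in none of them satisfies
\[
\lambda_{g+1-m}(\cN)\ge\frac c2\Big(\frac mg\Big)^{14},\qquad 1\le m\le g,
\]
with $c$ as in Theorem~\ref{t:main}. This applies in particular to Teichm\"uller curves.
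\end{corollary}

\begin{proof}
List the proper affine invariant submanifolds. If the statement fails, there is for each $k$ a manifold $\cN_k$ that violates the bound and lies in none of the first $k$ on the list. By the first fact $\nu_{\cN_k}\to\nu$. The second fact then contradicts Theorem~\ref{t:main}.
\end{proof}

\subsection{Deviations of trajectories}

Let $\gamma_T\in H_1(M,\R)$ be the class of a vertical segment of length $T$ with a fixed starting point, closed up by a path of bounded length. By Zorich's theorem \cite{Zorich97,Zorich99} and \cite{AV}, the following holds for almost every $X$ and almost every starting point. There are subspaces $H_0\subset\dots\subset H_g$ of $H_1(M,\R)$, with $\dim H_j=j$, such that
\[
\limsup_{T\to\infty}\frac{\log|\phi(\gamma_T)|}{\log T}=\lambda_j
\]
for every linear form $\phi$ that vanishes on $H_{j-1}$ but not on $H_j$.

\begin{corollary}
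For almost every $X$ in the principal stratum, almost every starting point, every $1\le m\le g$, and every subspace $U\subset H_1(M,\R)$ of dimension $g-m$,
\[
\limsup_{T\to\infty}\frac{\log\operatorname{dist}(\gamma_T,U)}{\log T}\ \ge\ c\Big(\frac mg\Big)^{14}.
\]
\end{corollary}

\begin{proof}
Some linear form vanishes on $U$ but not on $H_{g+1-m}$. Its exponent is at least $\lambda_{g+1-m}$.
\end{proof}

\section{Construction of the central period matrix}

Let $p_1,\dots,p_n$ be the simple zeros, so that $n=2g-2-\ell(\beta)$. Let $r_j(X)$ be the length of the shortest saddle connection with an endpoint at $p_j$. We write $D(x,r)$ for an open ball in the flat metric and $dA$ for the flat area. The ball $D(p_j,r_j/2)$ is an embedded cone of angle $4\pi$ that contains no other zero.

For $\alpha\in H^{1,0}(X)$ we set $f_\alpha=\alpha/\omega$. The Hodge norm is then $\|\alpha\|^2=\int|f_\alpha|^2\,dA$. For a matrix, or for a bilinear form on a Hermitian space, $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\infty$ are the trace, Hilbert--Schmidt and operator norms.

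\subsection{Real Rel and short saddle connections}

For $s\in\R^n$, the surface $\Rel_sX$ is obtained by moving each $p_j$ horizontally by $s_j$, while the absolute periods and the other zeros stay fixed. This defines an action of $\R^n$ on the full measure set of surfaces without horizontal saddle connections. It preserves $\nu$, and
\begin{equation}\label{e:commute}
a^t\Rel_s=\Rel_{e^ts}\,a^t ;
\end{equation}
see \cite{BSW} or \cite[Section 2.2]{CW}. The group $\{a^t\}\ltimes\R^n$ is simply connected. Parallel transport therefore identifies the cohomology of every surface $a^t\Rel_sX$ with that of $X$, and we use these identifications without further mention.

\begin{lemma}\label{l:short}
There is an absolute constant $\kappa$ such that, for all $r>0$,
\begin{itemize}
\item[(a)] $\nu\{X\text{ has a cylinder of circumference}<r\}\le\kappa r^2$;
\item[(b)] $\sum_{j}\nu\{r_j<r\}\le\kappa g r^2$;
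\item[(c)] $\int\sum_j r_j^{-1}\,d\nu\le(\kappa+2)g$.
\end{itemize}
\end{lemma}

\begin{proof}
By the Siegel--Veech formula \cite{Veech}, on surfaces of area $g$ the expected number of configurations of a given kind and of length less than $r$ is $\pi r^2/g$ times the corresponding Siegel--Veech constant.

For cylinders this constant is $(d-1)c_{\rm area}$, where $d\le4g-3$ is the complex dimension of the stratum \cite{Vorobets}. The area constant $c_{\rm area}$ is bounded uniformly over all strata \cite[Theorem 1.5]{CMSZ}. So the expected number of cylinders of circumference less than $r$ is at most $Cr^2$. This gives (a).

For saddle connections from $p_j$ to another given zero, of order $\beta_i$, the constant is $2(\beta_i+1)$ when homologous ones are counted once \cite[Theorem 1.3]{CMSZ}. These constants add up to at most $8g$. So $p_j$ is joined to a different zero by a saddle connection shorter than $r$ with probability at most $Cr^2$. A closed saddle connection at $p_j$ divides the angle $4\pi$ into $\pi$ and $3\pi$. It is therefore a whole boundary component of a cylinder, and each cylinder accounts for at most two zeros in this way. This gives (b).

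Finally, $\int\sum_jr_j^{-1}\,d\nu\le n+\int_1^\infty\kappa g\,u^{-2}\,du$, which gives (c).
\end{proof}

\subsection{The period matrix attached to an isotropic subspace}

Let $\mathfrak H_m$ be the Siegel space of symmetric complex $m\times m$ matrices $Z$ with $Y=\im Z$ positive definite. For $p\in\{1,2,\infty\}$, the norm
\[
|\dot Z|_p=\|Y^{-1/2}\dot Z\,Y^{-1/2}\|_p
\]
on tangent vectors is invariant under $Sp(2m,\R)$. Let $d_p$ be the associated path metric. We will also use the Cayley transform
\[
W(Z)=(Z+iI)^{-1}(Z-iI).
\]

\begin{lemma}\label{l:cayley}
For all $Z,Z'\in\mathfrak H_m$ we have $\|W(Z)\|_\infty<1$ and
\[
\|W(Z)-W(Z')\|_2\le\tfrac12\,d_2(Z,Z'),\qquad
\|W(Z)-W(Z')\|_2^2\le d_1(Z,Z').
\]
\end{lemma}

\begin{proof}
Put $N=(Z+iI)^{-1}Y^{1/2}$. A direct computation gives $I-WW^*=4NN^*$. Hence $\|W\|_\infty<1$ and $\|N\|_\infty\le\frac12$. Since
\[
\dot W=2i\,N\,(Y^{-1/2}\dot ZY^{-1/2})\,N^{T},
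\]
we get $\|W(Z)-W(Z')\|_p\le\frac12d_p(Z,Z')$ for each $p$. The last assertion follows from $\|\cdot\|_2^2\le\|\cdot\|_\infty\|\cdot\|_1$.
\end{proof}

Let $L\subset H^1(M,\R)$ be an isotropic subspace of dimension $g-m$. Choose a real symplectic basis $\gamma_1,\dots,\gamma_g,\gamma_1',\dots,\gamma_g'$ of $H_1(M,\R)$ in which $\gamma_{m+1},\dots,\gamma_g$ are Poincar\'e dual to a basis of $L$. Let $\theta_1,\dots,\theta_g$ be the holomorphic forms with $\int_{\gamma_j}\theta_i=\delta_{ij}$, and let $\Pi(X)=(\int_{\gamma_j'}\theta_i)\in\mathfrak H_g$ be the period matrix. Its imaginary part is the Gram matrix of the $\theta_i$. The forms $\theta_1,\dots,\theta_m$ span
\[
F_L(X)=\Big\{\alpha\in H^{1,0}(X):\int_M\alpha\wedge v=0\ \text{ for all }v\in L\Big\}.
\]

\begin{definition}[central period matrix]
The \emph{central period matrix} $Z_L(X)\in\mathfrak H_m$ is the upper left $m\times m$ block of $\Pi(X)$.
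\end{definition}

This is the period matrix of the Hodge structure induced on $L^\perp/L$. Another choice of basis changes it by an element of $Sp(2m,\R)$, and every such element occurs. So the distances $d_p(Z_L(X),Z_L(X'))$ do not depend on the basis, and we may arrange that $Z_L=iI$ at any one given surface.

We regard a tangent vector $\dot\Pi$ as the bilinear form on $H^{1,0}$ whose matrix in the basis $(\theta_i)$ is $\dot\Pi$. Then
\begin{equation}\label{e:restrict}
|\dot Z_L|_p=\big\|\dot\Pi|_{F_L}\big\|_p\le|\dot\Pi|_p .
\end{equation}
The period matrix depends holomorphically on the Beltrami coefficient, and its derivative is given by Rauch's formula (see \cite{Nag}). If the Beltrami coefficient in flat charts is $\epsilon\mu+O(\epsilon^2)$, then, up to a universal factor of modulus one,
\begin{equation}\label{e:rauch}
\dot\Pi(\alpha,\alpha')=2\int_M f_\alpha f_{\alpha'}\,\mu\,dA .
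\end{equation}

\subsection{The central period matrix along the Teichm\"uller flow}

For the rest of this section, fix $m$ with $1\le m<g$ and $\lambda_{g-m}>\lambda_{g+1-m}$, and put $\lambda=\lambda_{g+1-m}$. Let
\begin{equation}\label{e:flag}
L(X)=\Big\{v\in H^1(M,\R):\limsup_{k\to\infty}\frac1k\log\|v\|_{a^{-k}X}<-\lambda\Big\},
\end{equation}
where $k$ runs over the integers and $\|\cdot\|$ is the Hodge norm. For almost every $X$ this is the sum of the Oseledets spaces of $\lambda_1,\dots,\lambda_{g-m}$. It is isotropic, has dimension $g-m$, and is invariant under $a^t$.

Let $B(\alpha,\alpha')=\int f_\alpha f_{\alpha'}\,dA$. We use the following formulas.

\begin{theorem}[Kontsevich, Forni; see {\cite[Section 5]{Forni}, \cite[Sections 2 and 3]{FMZ}}]\label{t:forni}
With the notation above,
\[
\sum_{i=1}^g\lambda_i=\int\|B\|_2^2\,d\nu,\qquad
\sum_{i=1}^{g-m}\lambda_i=\int\Big(\|B\|_2^2-\big\|B|_{F_{L(X)}}\big\|_2^2\Big)\,d\nu .
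\]
\end{theorem}

\begin{lemma}\label{l:flow}
For every $T>0$,
\[
\int d_2\big(Z_{L(X)}(X),\,Z_{L(X)}(a^{-T}X)\big)^2\,d\nu(X)\le4T^2m\lambda .
\]
\end{lemma}

\begin{proof}
The flow $a^t$ corresponds to $\mu=1$ in \eqref{e:rauch}. By \eqref{e:restrict}, $Z_L$ moves along it with $d_2$-speed $2\|B|_{F_L}\|_2$. By Theorem~\ref{t:forni}, the mean square of this speed is $4(\lambda_{g+1-m}+\dots+\lambda_g)\le4m\lambda$. Now integrate over a time interval of length $T$, and use the Cauchy--Schwarz inequality and the invariance of $\nu$ and $L$.
\end{proof}

\subsection{The central period matrix along real Rel}

Near $p_j$ choose a holomorphic coordinate $w$ with $\omega=dz$ and $z=w^2$. Each $f_\alpha$ has at most a simple pole at $p_j$, and we write
\[
f_\alpha=\frac{c_j(\alpha)}{w}+\text{(holomorphic)}.
\]
This defines, up to sign, a linear form $c_j$ on $H^{1,0}(X)$. Distinct powers of $w$ are orthogonal on a ball about $p_j$, and the integral of $|w|^{-2}$ over the ball of radius $R$ is $4\pi R$. Taking $R=r_j/2$, we get
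\begin{equation}\label{e:cj}
\|c_j\|^2\le\frac1{2\pi r_j}.
\end{equation}

Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac14]$, is supported in $[0,\frac12)$, and satisfies $|\chi'|\le10$. Given $r\le r_j$, let $\chi_j$ be the function on $M$ that equals $\chi(|z|/r)$ on $D(p_j,r/2)$ and vanishes elsewhere.

\begin{lemma}\label{l:slide}
Let $J\subset\{1,\dots,n\}$, and suppose that $r_j(X)\ge r$ for all $j\in J$. For $\zeta\in\C^J$ with all $|\zeta_j|<r/20$, the form
\[
\omega+\sum_{j\in J}\zeta_j\,d\chi_j
\]
defines a translation surface $X(\zeta)$ with the following properties.
\begin{itemize}
\item[(a)] It coincides with $X$ outside the balls $D(p_j,r/2)$, $j\in J$, and $X(\zeta)=\Rel_\zeta X$ for real $\zeta$.
\item[(b)] The matrix $\Pi(X(\zeta))$ is holomorphic in $\zeta$. At $\zeta=0$, up to a universal factor of modulus one, $\partial\Pi/\partial\zeta_j=4\pi\,c_j\otimes c_j$.
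\end{itemize}
\end{lemma}

\begin{proof}
The balls are disjoint. On each of them the new flat coordinate is $z+\zeta_j\chi_j$, and $|\zeta_j\nabla\chi_j|<\frac12$. So the form defines a translation structure with the same zeros. Its absolute periods are unchanged, and $p_j$ is displaced by $\zeta_j$. This proves (a).

The Beltrami coefficient on the $j$-th ball is $\zeta_j\partial_{\bar z}\chi_j/(1+\zeta_j\partial_z\chi_j)$, which is holomorphic in $\zeta_j$. By Stokes' theorem,
\[
\int f_\alpha f_{\alpha'}\,\partial_{\bar z}\chi_j\,dA
=-\pi\operatorname{Res}_{p_j}(f_\alpha f_{\alpha'}\,dz)
=-2\pi\,c_j(\alpha)c_j(\alpha').
\]
Now (b) follows from \eqref{e:rauch}.
\end{proof}

The formula in (b) is Rauch's classical formula for the motion of a branch point; see \cite{KK} for its form on strata.

\begin{lemma}\label{l:rel}
For every $s\in\R^n$,
\begin{equation}\label{e:rel}
\int d_1\big(\Pi(X),\Pi(\Rel_sX)\big)\,d\nu(X)\le Cg\max_j|s_j| .
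\end{equation}
Moreover $L(\Rel_sX)=L(X)$ for almost every $X$.
\end{lemma}

\begin{proof}
Move the zeros one after another, each at unit speed. By Lemma~\ref{l:slide} and \eqref{e:cj}, while $p_j$ moves, the $d_1$-speed of $\Pi$ is $4\pi\|c_j\|^2\le2/r_j$. Every intermediate surface has law $\nu$. So the mean length of the path is at most $2\sum_j|s_j|\int r_j^{-1}d\nu$, and \eqref{e:rel} follows from Lemma~\ref{l:short}(c).

By \eqref{e:commute} and \eqref{e:rel}, the distance $d_1(\Pi(a^{-k}X),\Pi(a^{-k}\Rel_sX))$ has mean $O(e^{-k})$. These means are summable, so the distance tends to $0$ almost surely. The Hodge norms of $a^{-k}X$ and $a^{-k}\Rel_sX$ are then uniformly comparable, and \eqref{e:flag} defines the same subspace for both surfaces.
\end{proof}

\subsection{Holomorphic forms are detected at the zeros}

The last ingredient is a statement about a single surface. It is proved in Section~\ref{s:sampling}.

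\begin{proposition}\label{p:sampling}
There are absolute constants $C_1\ge1$ and $c_*>0$ with the following property. Let $X$ have genus $g$ and area $g$, let $0<r\le1$, and suppose that $X$ has no cylinder of circumference less than $r/5$. Let $J$ index a set of simple zeros with $r_j\ge r$, and put $b=2g-2-|J|$. If $F\subset H^{1,0}(X)$ is orthogonal to $\omega$ and has dimension $m\ge\max(1,C_1b)$, then
\[
\sum_{j\in J}r\,\big\|c_j|_F\big\|^2\ \ge\ c_*\Big(\frac{r^2m}{g}\Big)^2m .
\]
\end{proposition}

\section{Proof of Theorem~\ref{t:main}}

Let $C_0=2C_1$ and $\lambda=\lambda_{g+1-m}$. Increasing $m$ without changing $\lambda$ preserves the hypothesis and strengthens the conclusion. If $m=g$, then $\lambda=1$ and there is nothing to prove. So we may assume that $m<g$ and $\lambda_{g-m}>\lambda$, as in the previous section. Put
\[
\delta=\frac mg,\qquad r^2=\frac{\delta}{32\,\kappa\,C_1},
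\]
where we take $\kappa\ge1$. Let $\rho\in(0,\frac12]$ be a number to be chosen below, and put $t=\rho r/20$.

\head{A pair of random surfaces.}
Choose $X$ at random with law $\nu$. Independently, choose a uniformly random vector of signs $\sigma\in\{\pm1\}^n$. Let
\[
J=\{j:r_j(X)\ge2r\}.
\]
Write $\sigma=\sigma'+\sigma''$, where $\sigma'$ is supported on $J$ and $\sigma''$ is supported off $J$. Set
\[
X_0=\Rel_{t\sigma''}X,\qquad X_\pm=\Rel_{\pm t\sigma'}X_0=\Rel_{t(\sigma''\pm\sigma')}X .
\]
Conditionally on $X$, each of the two vectors $\sigma''\pm\sigma'$ is uniform in $\{\pm1\}^n$. Each is therefore independent of $X$, and \emph{both $X_+$ and $X_-$ have law $\nu$}. By Lemma~\ref{l:rel}, almost surely
\[
L(X_+)=L(X_-)=L(X).
\]
We call this subspace $L$. We write $Z=Z_L$, normalized so that $Z(X_0)=iI$, and $F=F_L(X_0)$. We will estimate, from above and from below, the random variable
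\[
\Delta=\big\|W(Z(X_+))-W(Z(X_-))\big\|_2 .
\]

\begin{claim}\label{c:upper}
For every $T>0$ we have $\E\,\Delta^2\le6T^2m\lambda+Cg\,e^{-T}$.
\end{claim}

\begin{proof}
Pass from $X_+$ to $X_-$ through $a^{-T}X_+$ and $a^{-T}X_-$. Lemma~\ref{l:cayley} gives
\[
\Delta^2\le\frac34\sum_{\pm}d_2\big(Z(X_\pm),Z(a^{-T}X_\pm)\big)^2
+3\,d_1\big(Z(a^{-T}X_+),Z(a^{-T}X_-)\big).
\]
Since $X_\pm$ has law $\nu$ and $L=L(X_\pm)$, Lemma~\ref{l:flow} bounds the mean of the first term by $6T^2m\lambda$. By \eqref{e:restrict}, the distance in the second term is at most
\[
\sum_\pm d_1\big(\Pi(a^{-T}X),\Pi(a^{-T}X_\pm)\big).
\]
By \eqref{e:commute}, $a^{-T}X_\pm$ is obtained from $a^{-T}X$ by a Rel vector that is independent of $X$ and has entries $\pm te^{-T}$. So \eqref{e:rel} bounds the mean of this sum by $Cge^{-T}$.
\end{proof}

Along the Rel path from $X$ to $X_0$, parametrized by $[0,1]$, the length of a saddle connection issuing from $p_j$, $j\in J$, changes at rate at most $t$. The function $r_j$ is locally the minimum of finitely many such lengths. Hence
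\[
r_j(X_0)\ge2r-t\ge r\qquad\text{for }j\in J .
\]
Lemma~\ref{l:slide} therefore applies to $X_0$, and $X_\pm=X_0(\pm t\sigma')$.

Let $\cG$ be the event that $n-|J|\le m/(2C_1)$ and that $X_0$ has no cylinder of circumference less than $r/5$. This event depends only on $X$ and $\sigma''$.

\begin{claim}\label{c:good}
The event $\cG$ has probability at least $\frac12$. On $\cG$, almost surely,
\begin{equation}\label{e:trace}
\sum_{j\in J}r\,\big\|c_j|_F\big\|^2\ge c\,\delta^4m,
\end{equation}
where the $c_j$ are taken on $X_0$.
\end{claim}

\begin{proof}
By Lemma~\ref{l:short}(b), the mean of $n-|J|$ is at most $4\kappa gr^2=m/(8C_1)$. So the first condition fails with probability at most $\frac14$.

Suppose that $X_0$ has a cylinder of circumference less than $r/5$. No $p_j$ with $j\in J$ lies on its boundary, and every boundary point is within $r/5$ of a zero on the boundary. Such a $p_j$ is at distance at least $r$ from every other zero. So the cylinder misses $D(p_j,r/2)$ for all $j\in J$, and it survives in $X_+$ by Lemma~\ref{l:slide}(a). By Lemma~\ref{l:short}(a), this has probability at most $\kappa r^2\le\frac14$.

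On $\cG$ we have
\[
2g-2-|J|=\ell(\beta)+(n-|J|)\le m/C_1 .
\]
Since $\lambda<\lambda_1$, the space $L$ contains the expanding line in the plane spanned by the real and imaginary parts of $[\omega]$. Rel does not change the class $[\omega]$. A holomorphic form $\alpha$ always satisfies $\int\alpha\wedge\omega=0$, so every $\alpha\in F$ also satisfies $\int\alpha\wedge\bar\omega=0$. Thus $F$ is orthogonal to $\omega$ on $X_0$, and Proposition~\ref{p:sampling} gives \eqref{e:trace}.
\end{proof}

\begin{claim}\label{c:lower}
The number $\rho$ can be chosen, depending only on $\delta$, so that $\E\,\Delta^2\ge c\,\delta^{27/2}m$.
\end{claim}

\begin{proof}
Condition on values of $X$ and $\sigma''$ in $\cG$. The signs $\sigma_j$, $j\in J$, are still independent and uniform. For complex $|\tau|<1$ put
\[
\Phi(\tau)=W\Big(Z\big(X_0(\tau r\sigma'/20)\big)\Big),
\]
so that $\Delta=\|\Phi(\rho)-\Phi(-\rho)\|_2$. The function $\Phi$ is holomorphic, and $\|\Phi\|_\infty<1$. By Cauchy's estimate, all its Taylor coefficients have operator norm at most $1$. Since $\rho\le\frac12$, this gives
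\begin{equation}\label{e:taylor}
\big\|\Phi(\rho)-\Phi(-\rho)-2\rho\,\Phi'(0)\big\|_2\le4\rho^3\sqrt m .
\end{equation}

The basis $\theta_1,\dots,\theta_m$ of $F$ is orthonormal, because $Z(X_0)=iI$. By Lemma~\ref{l:slide}(b), $\Phi'(0)$ is a nonzero absolute constant times the matrix of
\[
\sum_{j\in J}\sigma_j\,r\,(c_j\otimes c_j)|_F
\]
in this basis. The $j$-th term has Hilbert--Schmidt norm $r\|c_j|_F\|^2$. Averaging over the signs removes the cross terms. By the Cauchy--Schwarz inequality, \eqref{e:trace} and $|J|\le2g$,
\[
\E_{\sigma'}\|\Phi'(0)\|_2^2
=c\sum_{j\in J}\big(r\|c_j|_F\|^2\big)^2
\ge\frac{c\,(\delta^4m)^2}{2g}\ \ge\ c_{**}\,\delta^9m ,
\]
for an absolute constant $c_{**}\le1$. Together with \eqref{e:taylor}, this gives
\[
\E_{\sigma'}\Delta^2\ge2\rho^2c_{**}\delta^9m-16\rho^6m .
\]
Choose $\rho$ by $\rho^4=c_{**}\delta^9/16$. Then $\rho\le\frac12$, and the right side equals $\frac14c_{**}^{3/2}\delta^{27/2}m$. Since $\cG$ has probability at least $\frac12$, the claim follows.
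\end{proof}

We combine Claims~\ref{c:upper} and~\ref{c:lower} and divide by $m$. For every $T>0$,
\[
c\,\delta^{27/2}\le6T^2\lambda+C\delta^{-1}e^{-T}.
\]
Take $T=C'(1+\log(1/\delta))$, with $C'$ so large that the last term is at most half of the left side. Then
\[
\lambda\ \ge\ \frac{c\,\delta^{27/2}}{(1+\log(1/\delta))^2}\ \ge\ c\,\delta^{14}.
\]
This proves Theorem~\ref{t:main}. \qed

\section{Proof of Proposition~\ref{p:sampling}}\label{s:sampling}

Let $X$, $r$, $J$ and $b$ be as in the proposition. Let $\Sigma$ be the set of zeros other than the $p_j$, $j\in J$. Their orders add up to $b$, so their cone angles add up to at most $4\pi b$. We first prove a Poincar\'e inequality that holds after a limited number of linear conditions have been imposed.

\begin{lemma}\label{l:poincare}
For every integer $K\ge1$ there is a linear subspace of $C^\infty(M,\C)$, of codimension at most $C_2\big(b+g/(r^2K)\big)$, on which
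\[
\min_{y\in\C}\int_M|u-y|^2\,dA\le CK^2r^2\int_M|\nabla u|^2\,dA .
\]
\end{lemma}

\begin{proof}
Put $\epsilon=r/40$, and let $M'$ be the set of points at distance at least $10\epsilon$ from $\Sigma$.

\head{Balls centered in $M'$.}
Let $x\in M'$. If $x$ is within $10\epsilon$ of some $p_j$, $j\in J$, then $D(x,10\epsilon)$ lies in the cone $D(p_j,r/2)$. Otherwise $D(x,10\epsilon)$ contains no zero and is the image of a Euclidean disc. In that case $D(x,4\epsilon)$ is embedded, because an overlap would produce a cylinder of circumference less than $8\epsilon=r/5$.

In both cases $D(x,9\epsilon)$ has area at most $C\epsilon^2$, and each ball of radius $\epsilon/2$ centered in $D(x,2\epsilon)$ has area at least $\pi\epsilon^2/4$. Let $u_x$ be the average of $u$ over $D(x,2\epsilon)$, and put $e_x=\int_{D(x,4\epsilon)}|\nabla u|^2$. Halving angles maps the cone of angle $4\pi$ onto the plane, and multiplies distances by factors between $\frac12$ and $1$. So the Poincar\'e inequality for a planar disc gives, in both cases,
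\begin{equation}\label{e:local}
\int_{D(x,2\epsilon)}|u-u_x|^2\le C\epsilon^2e_x .
\end{equation}

\head{A graph.}
Let $V$ be a maximal $\epsilon$-separated subset of $M'$. The balls $D(x,\epsilon)$, $x\in V$, cover $M'$, and the balls $D(x,\epsilon/2)$ are disjoint. By the area bounds above, $|V|\le Cg/r^2$, and the balls $D(x,4\epsilon)$ have bounded overlap.

Join two points of $V$ by an edge when their distance is at most $2\epsilon$. This graph has bounded degree. For adjacent $x$ and $x'$, the balls of radius $2\epsilon$ share a ball of radius $\epsilon/2$. So \eqref{e:local} gives
\begin{equation}\label{e:edge}
|u_x-u_{x'}|^2\le C(e_x+e_{x'}).
\end{equation}

If $\Sigma$ is empty, the graph is connected. Otherwise, follow a path from a vertex to $\Sigma$ until it leaves $M'$. This shows that every component of the graph has a vertex within $11\epsilon$ of $\Sigma$. Every point of the $12\epsilon$-neighborhood of $\Sigma$ is joined to $\Sigma$ by a straight segment of length less than $12\epsilon$, so this neighborhood has area at most $Cb\epsilon^2$. Hence there are at most $Cb$ such vertices. In either case the graph has at most $1+Cb$ components.

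A finite connected graph of bounded degree can be divided into connected clusters of at most $CK$ vertices, all but one of which have at least $K$ vertices. To see this, root a spanning tree, and repeatedly remove a lowest vertex that has at least $K-1$ descendants, together with those descendants. We do this in each component. This gives at most $|V|/K+1+Cb$ clusters, and we select one vertex in each.

Suppose that $u_x=y$ at the selected vertex of a cluster $\Gamma$. By \eqref{e:edge} and the Cauchy--Schwarz inequality along a path in $\Gamma$,
\[
|u_{x'}-y|^2\le CK\sum_{x\in\Gamma}e_x\qquad\text{for all }x'\in\Gamma .
\]
With \eqref{e:local}, this yields
\begin{equation}\label{e:cluster}
\sum_{x'\in\Gamma}\int_{D(x',\epsilon)}|u-y|^2\le CK^2\epsilon^2\sum_{x\in\Gamma}e_x .
\end{equation}

\head{The neighborhood of $\Sigma$.}
The zero nearest to a point of $M\setminus M'$ belongs to $\Sigma$. So $M\setminus M'$ is covered by the Voronoi cells of the points of $\Sigma$, truncated at radius $10\epsilon$. In polar coordinates about its zero, each truncated cell is star-shaped with locally convex boundary (see \cite{MS}). Cut the cells into sectors of angle $\pi$. We obtain at most $4b$ convex planar sets with disjoint interiors and with diameter at most $20\epsilon$. If $u$ has average $y$ on such a set $P$, then the Payne--Weinberger inequality for convex domains \cite{PW} gives
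\begin{equation}\label{e:convex}
\int_P|u-y|^2\le\Big(\frac{20\epsilon}{\pi}\Big)^2\int_P|\nabla u|^2 .
\end{equation}

\head{Conclusion.}
We require that the numbers $u_x$ at the selected vertices, and the averages of $u$ over the sets $P$, all have one common value $y$. The number of linear conditions is one less than the number of these averages, so it is at most $|V|/K+Cb$. Adding \eqref{e:cluster} and \eqref{e:convex} over all clusters and all sectors, and using the bounded overlap, we obtain the lemma.
\end{proof}

We now turn to the proposition. Let $F_1\subset F$ consist of the forms $\alpha$ for which $f_\alpha$ has no pole on $\Sigma$. It has codimension at most $b$. For $\alpha\in F_1$ put
\[
S(\alpha)=r\sum_{j\in J}|c_j(\alpha)|^2,\qquad
u_\alpha=f_\alpha-\sum_{j\in J}\chi_j\,\frac{c_j(\alpha)}{w},
\]
where in the $j$-th term $w$ is the coordinate at $p_j$. The function $u_\alpha$ is smooth on $M$ and depends linearly on $\alpha$. The balls $D(p_j,r/2)$ are disjoint, and the integral of $|w|^{-2}$ over each of them is $2\pi r$. Since $f_\alpha$ is holomorphic away from the $p_j$, we get
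\[
\int|f_\alpha-u_\alpha|^2\le C\,S(\alpha),\qquad
\int|\partial_{\bar z}u_\alpha|^2\le Cr^{-2}S(\alpha).
\]
On a closed surface $\int du\wedge d\bar u=0$, which says that $\int|\partial_zu|^2=\int|\partial_{\bar z}u|^2$. Therefore
\[
\int|\nabla u_\alpha|^2=4\int|\partial_{\bar z}u_\alpha|^2\le Cr^{-2}S(\alpha).
\]

Take $C_1=4(C_2+1)$ and $K=\lceil4C_2\,g/(r^2m)\rceil$. Since $r^2m\le g$, we have $K\le Cg/(r^2m)$. Let $F_2\subset F_1$ consist of the forms $\alpha$ for which $u_\alpha$ lies in the subspace of Lemma~\ref{l:poincare}. Its codimension in $F$ is at most
\[
(C_2+1)\,b+\frac{C_2\,g}{r^2K}\le\frac m4+\frac m4,
\]
so $\dim F_2\ge m/2$.

Let $\alpha\in F_2$. Since $\alpha$ is orthogonal to $\omega$, the function $f_\alpha$ has mean zero. Hence
\[
\|\alpha\|^2=\min_{y\in\C}\int|f_\alpha-y|^2
\le2\int|f_\alpha-u_\alpha|^2+2\min_{y\in\C}\int|u_\alpha-y|^2
\le CK^2S(\alpha).
\]
Summing over an orthonormal basis of $F_2$, we obtain
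\[
\sum_{j\in J}r\,\big\|c_j|_F\big\|^2\ \ge\ \frac{m}{2CK^2}\ \ge\ c_*\Big(\frac{r^2m}g\Big)^2m .
\]
This proves Proposition~\ref{p:sampling}. \qed

\end{document}
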